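\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gpl}{\Gamma^{\mathrm{pl}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
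\DeclareMathOperator{\tr}{tr}

\title[A global congruence relation]{A global congruence relation and plectic symmetry for unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Eichler--Shimura congruence relation from one Frobenius element to arbitrary tuples of Galois elements, on the integral $\ell$-adic cohomology of compact unitary Shimura varieties of any signature over totally real fields other than $\Q$. We construct the global action predicted by Nekov\'a\v r and Scholl for an open subgroup of the plectic group, which is the whole group when the CM field is generic. For the simple Shimura varieties attached to division algebras we deduce that the cohomology is a semisimple Galois module for every $\ell$.
\end{abstract}
\maketitle

\section{Introduction}

Consider a Shimura variety with group $G$ and reflex field $E$, and write $\Gamma_L$ for the absolute Galois group of a field $L$. The $\ell$-adic cohomology of the variety carries commuting actions of $\Gamma_E$ and of the Hecke algebra. The congruence relation of Blasius and Rogawski \cite{BR} links them one prime at a time: a Frobenius element is a root of the Hecke polynomial. It was proved in many cases by studying cycles of $p$-isogenies, among others by Faltings--Chai \cite{FC}, by Wedhorn \cite{Wed}, by Li \cite{Li} for GSpin Shimura varieties, and by Lee \cite{Lee1}. It is now known for all Shimura varieties of abelian type \cite{Wu,DHKZ}.

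The relation is meant to serve a description of the cohomology as a module over the global Galois group. For this, a relation that involves one element at a time is not enough. The following two conjectures, which we state for compact varieties, ask for more.

\begin{conjecture}[Grothendieck--Serre]\label{conjss}
The action of $\Gamma_E$ on the cohomology with coefficients in an automorphic $\Ql$-local system is semisimple.
\end{conjecture}

\begin{conjecture}[Nekov\'a\v r--Scholl {\cite[Conjecture 6.1]{NS}}]\label{conjpl}
If $G$ is a Weil restriction from a totally real field, then the cohomology complex lifts canonically from the derived category of $\Gamma_E$-modules to that of modules over the plectic reflex Galois group.
\end{conjecture}

Nekov\'a\v r \cite{Nek} used congruence relations to prove semisimplicity for quaternionic Shimura varieties. In higher rank, Fayad--Nekov\'a\v r \cite{FN} and Lee \cite{Lee2} treat individual Hecke eigenspaces, under hypotheses of strong irreducibility and Hodge--Tate regularity. Conjecture \ref{conjpl} has a function field analogue, proved by Li-Huerta \cite{LH}, and a local form, proved at split primes in \cite[Theorem IV]{DHKZ}. For Hilbert modular varieties, Jiang and Pan \cite{JP} obtain a plectic action on a localization of the locally analytic completed cohomology.

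We work in the following setting. Let $F\subset\overline\Q$ be a CM field whose maximal totally real subfield $F^+$ is not $\Q$. Let $B$ be a central simple $F$-algebra of degree $n\ge2$ with an involution of the second kind, and let $G$ be the Weil restriction to $\Q$ of its unitary group. Assume that $G$ is anisotropic and that $G(\mathbb R)$ is not compact. Above each real place of $F^+$ where the unitary group is indefinite choose an embedding $\tau:F\to\overline\Q$, and let $(k_\tau,n-k_\tau)$ be the signature there. Let $\Phi$ be the set of these $\tau$. We use the Shimura datum whose Hodge cocharacter is $(1^{k_\tau},0^{n-k_\tau})$ at $\tau\in\Phi$ and is trivial at the definite places. For neat $K=\prod K_p$, the variety $X_K$ is smooth and projective of dimension $d=\sum k_\tau(n-k_\tau)$. Cohomology is always taken over $\overline\Q$.

Let $\mathfrak S$ be the group of permutations of $\Phi$ preserving $\tau\mapsto k_\tau$. Choose $\sigma_\tau\in\Gamma_\Q$ extending $\tau$. The reflex group $\Gamma_E$ permutes $\Phi$, and the elements $\sigma_{g\tau}^{-1}g\sigma_\tau$ define an embedding of it in
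\[
\Gpl=\Gamma_F^{\Phi}\rtimes\mathfrak S .
\]
This is the quotient of the plectic reflex group of \cite{NS} obtained by forgetting the definite places. Put
\[
\Pi=\Gamma_E\cdot\Gamma_F^\Phi\subset\Gpl .
\]
The subgroup $\Pi$ is open. It equals $\Gpl$ when $\Gamma_E\to\mathfrak S$ is surjective. This holds if the $k_\tau$ are distinct, and it holds for every signature if the Galois closure $\widetilde F$ of $F$ has the generic Galois group $\{\pm1\}\wr S_{[F^+:\Q]}$.

Let $\ell$ be any prime. Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$ containing $\sqrt p$ for all primes $p\neq\ell$. Let $M$ be a finitely generated $\cO$-module with a continuous action of $K_\ell$, viewed as a sheaf on $X_K$. Let $S$ be a finite set of primes containing $\ell$, the primes ramified in $F$, and those where $K_p$ is not hyperspecial.

\begin{theorem}\label{A}
The complex $R\Gamma(X_K,M)$ lifts canonically from the derived category of continuous $\Gamma_E$-modules to that of continuous $\Pi$-modules. The lift is functorial in $M$ and compatible with Hecke correspondences. For a prime $\fp$ of $F$ of degree one outside $S$, a Frobenius element at $\fp$ in the $\tau$-th factor of $\Gamma_F^\Phi$ acts on cohomology as the corresponding partial Frobenius.
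\end{theorem}

In particular Conjecture \ref{conjpl} holds for $X_K$, with integral coefficients, whenever $\Pi=\Gpl$.

An $n$-dimensional representation $\rho$ of $\Gamma_F$ gives a representation
\[
r(\rho)=\bigotimes_{\tau\in\Phi}\big(\wedge^{k_\tau}\rho\big)\big(k_\tau(k_\tau-1)/2\big)
\]
of $\Gpl$, where the parenthesis is a Tate twist and $\mathfrak S$ permutes the factors. For an $n\times n$ matrix $x$ put $a_i(x)=\tr\wedge^ix$. Let $b_{\tau,i}(x)$ be the coefficient of $Y^i$ in $\wedge^{k_\tau}(1+Yx)$, acting on the $\tau$-th tensor factor. Thus each $g\in\Gamma_F$ gives operators $a_i(g)$ and $b_{\tau,i}(g)$ on $r(\rho)$, by taking $x=\rho(g)$.

\begin{theorem}[Global congruence relation]\label{B}
There are continuous maps $a_i,b_{\tau,i}:\Gamma_F\to\End H^j(X_K,M)$ with the following properties.
\begin{enumerate}
\item For $\fp$ of degree one outside $S$, $a_i(\Fr_\fp)$ is the Hecke operator $T_{\fp,i}$ of \S\ref{secJ}.
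\item Let $P$ be a noncommutative polynomial over $\cO$ in the symbols $a_i(g)$, $b_{\tau,i}(g)$ and $\gamma$, where $g$ ranges over $\Gamma_F$ and $\gamma$ over $\Pi$. If $P$ vanishes on $r(\rho)$ for every continuous $\rho:\Gamma_F\to\GL_n(\Ql)$, then $P$ vanishes on $H^j(X_K,M)$.
\end{enumerate}
\end{theorem}

The usual congruence relation corresponds to the Cayley--Hamilton identity for a single $\gamma$. Identities in several variables are what one expects from V.~Lafforgue's excursion operators \cite{Laf} and from Zhu's conjectures \cite{Zhu}. The theorem holds in every degree, with no localization and no nilpotent ideal.

The map $a_1$ attaches a semisimple representation $\rho_\pi:\Gamma_F\to\GL_n(\Ql)$ to each Hecke eigensystem $\pi$ in characteristic zero. The maps $a_i$ attach a residual representation $\bar\rho_\fm$ to each maximal ideal $\fm$ of the algebra $\T(K,M)$ generated by the $T_{\fp,i}$ on $H^*(X_K,M)$.

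\begin{theorem}\label{C}
Let $V$ be an algebraic representation of $G$ over $\Ql$, and let $j\ge 0$.
\begin{enumerate}
\item Suppose that $B$ is a division algebra which at each place is either split or a division algebra. Then $H^j(X_K,V)$ is a semisimple $\Gamma_E$-module.
\item For any $B$, if $\rho_\pi$ is irreducible, then the eigenspace $H^j(X_K,V)[\pi]$ is a direct sum of copies of $r(\rho_\pi)$.
\item If $\bar\rho_\fm$ is absolutely irreducible, then it lifts to a representation $\rho_\fm$ over $\T(K,M)_\fm$ with $a_i(\rho_\fm(\Fr_\fp))=T_{\fp,i}$, and
\[
H^j(X_K,M)_\fm\cong r(\rho_\fm)\otimes_{\T(K,M)_\fm}N^j
\]
for a Hecke module $N^j$ with trivial Galois action. For $R\Gamma(X_K,M)_\fm$, Theorem \ref{A} holds with $\Gpl$ in place of $\Pi$.
\end{enumerate}
\end{theorem}

Parts (2) and (3) give the shape found by Kottwitz \cite{Kot} before semisimplification. They allow $r(\rho)$ to be reducible and to have repeated Hodge--Tate weights. For curves, (3) goes back to Carayol \cite{Cay}; see also \cite[\S5]{Sch}. We do not obtain the action of all of $\Gpl$ in general, and we do not prove Conjecture \ref{conjss} for general endoscopic eigenspaces. Noncompact varieties and groups of other types, including GSpin, are not treated.

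The proof rests on two facts. The first is that, after adding level at infinitely many auxiliary primes, the whole cohomology complex can be recovered from its middle cohomology group $\bH$. The other cohomology groups behave like sheaves supported in infinite codimension, and a Hartogs principle applies. The second is that $\bH$ is detected by automorphic forms whose Galois representations have the largest possible image. On such forms the one-prime congruence relation already determines the Galois action. Every identity that is valid for them then propagates to all of the cohomology.

Section \ref{sec2} recalls the results that we take from the literature. Sections \ref{sec3} and \ref{sec4} prove the two facts. Theorems \ref{A} and \ref{B} are proved in Section \ref{sec5}, and Theorem \ref{C} in Section \ref{sec6}.

\section{The Hecke polynomial and Galois representations}\label{sec2}

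This section collects the two main external inputs and introduces the complex on which we work. Frobenius elements are geometric.

\subsection{The congruence relation at one prime}\label{secJ}
The dual group $\widehat G$ is a product of copies of $\GL_n$, which we index by a CM type containing $\Phi$. The Hodge cocharacter gives the representation $r_\mu=\bigotimes_{\tau\in\Phi}\wedge^{k_\tau}$ of $\widehat G\rtimes\Gamma_E$. Let $w\in\Gamma_\Q$ be a Frobenius element at $p\notin S$, and let $f\ge1$ be minimal with $w^f\in\Gamma_E$. Following Xiao--Zhu \cite{XZ}, let $J_w$ be the $\cO$-algebra of $\widehat G$-equivariant maps $\widehat G\rtimes w\to\End(r_\mu)$.

The scalar-valued maps form the spherical Hecke algebra $\cH_p$, by the Satake isomorphism. The algebra $J_w$ also contains
\[
\varphi:x\longmapsto p^{fd/2}r_\mu(x^f),
\]
whose characteristic polynomial is the Hecke polynomial.

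Suppose that $w$ fixes some $\tau\in\Phi$. Then $\sigma_\tau^{-1}w\sigma_\tau\in\Gamma_F$ is a Frobenius element at a prime $\fp$ of degree one, and all such Frobenius elements arise in this way. The component $x_\tau$ of $x$ transforms by ordinary conjugation, so we may put
\[
T_{\fp,i}=a_i(p^{(n-1)/2}x_\tau)\in\cH_p,\qquad U_{\tau,w,i}=b_{\tau,i}(p^{(n-1)/2}x_\tau)\in J_w .
\]
The \emph{partial Frobenius} is $p^{-k_\tau(k_\tau-1)/2}U_{\tau,w,k_\tau}$.

\begin{theorem}[{\cite[\S5]{DHKZ}, \cite[Chapters IX, X]{FS}}]\label{local}
The algebra $J_w$ acts on the functor $N\mapsto R\Gamma(X_K,N)$ on finite smooth $\cO[K^p]$-modules, commuting with the Hecke correspondences away from $p$. The subalgebra $\cH_p$ acts by Hecke operators, and $\varphi$ acts as $w^f$.
\end{theorem}

Here is how the references give this statement. The cohomology at infinite level at $p$ is, up to shift and twist, the stalk at the trivial bundle of the Hecke functor of $r_\mu$ applied to a sheaf on $\mathrm{Bun}_G$. That sheaf is pushed forward from the Igusa stack, to which $N$ descends. The centre of $G$ is connected, so the spectral action exists for all $\ell$. The algebra $J_w$ acts through evaluation of the universal $L$-parameter at $w$. For Hodge type see also \cite{XZ,Wu}. The various sign conventions only decide whether a representation or its contragredient appears, and we normalize the Satake isomorphism so that the theorem holds as written. By Cayley--Hamilton, the theorem contains the relation of \cite{BR}.

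\subsection{Galois representations in regular weight}
Write $G_{\Ql}=\prod_\sigma\GL_n$, where $\sigma$ runs through one embedding $F\to\Ql$ in each conjugate pair. Let $V_\lambda$ be the representation of highest weight $\lambda=(\lambda_{\sigma,i})$. We call $\lambda$ \emph{regular} if $\lambda_{\sigma,1}>\dots>\lambda_{\sigma,n}$ for all $\sigma$. The spherical Hecke operators act semisimply on $H^*(X_K,V_\lambda)$. For regular $\lambda$ this cohomology lies in degree $d$ \cite{VZ}.

\begin{theorem}\label{galois}
Let $\lambda$ be regular and let $\pi$ be an eigensystem in $H^d(X_K,V_\lambda)$. There is a semisimple $\rho_\pi:\Gamma_F\to\GL_n(\Ql)$ such that:
\begin{enumerate}
\item $\rho_\pi$ is unramified outside $S$, and there it corresponds to the base change of the Satake parameter of $\pi$, twisted by $|\cdot|^{(1-n)/2}$;
\item $\rho_\pi$ is de Rham, and its Hodge--Tate weights at $\sigma$, and those at $\bar\sigma$, are distinct and of the form $\pm\lambda_{\sigma,i}+c_i$, where the sign (the same for all $i$) and the $c_i$ do not depend on $\lambda$;
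\item the conductors of its Weil--Deligne representations at all finite places are bounded in terms of $K$ alone.
\end{enumerate}
\end{theorem}

This combines Labesse's base change \cite[Th\'eor\`eme 5.1, Corollaire 5.3]{Lab}, which is where $F^+\ne\Q$ is used, with \cite{Shin,CH} and local-global compatibility \cite{Car}. For (3), apply Labesse's trace identity to the product of the characteristic function of $K$ and an Euler--Poincar\'e function. In regular weight all contributions of $\pi$ have the same sign. Hence the base change has nonzero twisted trace against one of finitely many functions on finite adelic groups. These functions do not depend on $\lambda$, so the conductor is bounded.

By (1), the Hecke polynomial of $w$, evaluated at $\pi$, is the characteristic polynomial of $w^f$ on $r(\rho_\pi)$.

\subsection{The auxiliary tower}
Choose an infinite set of primes $q\notin S$ which split completely in $F$ and tend $\ell$-adically to $1$. Let $Q$ be its union with $S$. Then $Q$ has density zero. By a \emph{level} we mean an open subgroup $K'=\prod K'_p$ of $K$ with $K'_p=K_p$ for $p\notin Q$. Put
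\[
K_Q=\prod_{p\in Q}K_p,\qquad\Lambda=\cO[[K_Q]],\qquad \cH=\bigotimes_{p\notin Q}\cH_p .
\]
The ring $\cH$ is a domain. From now on eigensystems are characters of $\cH$.

Let $\mathcal D(\Lambda)$ be the bounded above derived $\infty$-category of compact right $\Lambda$-modules. Let
\[
C=R\Gamma(X_K,\Lambda)=\varprojlim_{K'}R\Gamma(X_{K'},\cO),
\]
where the transition maps are traces. A triangulation of $X_K(\mathbb C)$ represents $C$ by finite free $\Lambda$-modules in degrees $[0,2d]$. Thus $\End(C)$ is a profinite ring, and
\begin{equation}\label{descend}
R\Gamma(X_K,M)=C\otimes^L_\Lambda M .
\end{equation}
\'Etale cohomology lifts $C$ to $\mathcal D(\Lambda[[\Gamma_E]])$. By Theorem \ref{local} there are homomorphisms $J_w\to\End(C)$ for all $p\notin Q$. We put $\bH=H^d(C)$.

\section{The cohomology outside the middle degree}\label{sec3}

In this section we show that $\bH$ determines $C$.

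\subsection{An annihilator at auxiliary primes}
For $q\in Q\setminus S$ the group $K_q$ is a product of copies of $\GL_n(\Z_q)$. Let $I_q$ be the standard Iwahori subgroup and $I_q^+$ its pro-$q$ radical. Let $\Delta_q$ be the Sylow $\ell$-subgroup of $I_q/I_q^+$. A generator $\zeta$ of the Sylow $\ell$-subgroup of $\F_q^\times$ gives elements $\delta_1,\dots,\delta_n\in\Delta_q$ for each factor $\GL_n$. Define
\[
D_q=\prod_{\text{factors}}\ \prod_{i<j}(\delta_i-\delta_j)\in\cO[\Delta_q].
\]

\begin{proposition}\label{vander}
Let $K'$ be a level with $K'_q=I_q^+$ and with $K'_\ell$ small enough. Then $D_q^d$ kills $H^j(X_{K'},\cO)$ for $j\ne d$.
\end{proposition}

What matters is that the exponent is independent of $q$ and $K'$. The statement is related to the vanishing theorem of Caraiani--Scholze \cite{CS} and to the uniform annihilators of \cite{AHTW}, which use unramified Hecke operators. The proof uses Oort--Tate generators, as in \cite{HR}.

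\begin{proof}
It suffices to treat the coefficients $\cO/\ell^m$. Inversion on $\Delta_q$ multiplies $D_q$ by a unit, so by Poincar\'e duality we may assume $j<d$. The assertion is topological, and $X_{K'}(\mathbb C)$ is an $I_q$-stable union of components of a PEL Shimura variety for the similitude group, with level $\Z_q^\times\times I_q^+$ at $q$. We prove the assertion for that variety.

Let $\mathcal X$ be the model of Iwahori level over $W=W(\overline\F_q)$ \cite{RZ}. For each factor $\GL_n$ it carries a chain $\mathcal G_0\to\dots\to\mathcal G_n=\mathcal G_0$ of $q$-divisible groups of height $n$. The kernels $H_i$ have order $q$, and the composite is multiplication by $q$. The model $\mathcal X$ is proper over the hyperspecial model, and the latter is projective because $G$ is anisotropic \cite[5.3.3.1]{Lan}. The cover $u$ of level $I_q^+$ of the generic fibre classifies generators of all the $H_i$. Our cohomology is that of the nearby cycles $\Psi=R\Psi u_*(\cO/\ell^m)$ on the special fibre.

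The ordinary locus $\mathcal U$ of the special fibre is finite over the ordinary locus at hyperspecial level. The latter is the nonvanishing locus of the Hasse invariant, a section of an ample line bundle. Hence $\mathcal U$ is affine. Since $\Psi[d]$ is perverse, $H_c^j(\mathcal U,\Psi)=0$ for $j<d$. Thus $H^j$ injects into the cohomology of $\Psi$ on the complement of $\mathcal U$. Only the cohomology sheaves of degrees $0,\dots,j$ contribute there. It remains to show that $D_q$ kills the stalks of these sheaves at every non-ordinary point $x$.

We use the local model diagram $\mathcal X\leftarrow\widetilde{\mathcal X}\to\mathcal M$, in which both maps are smooth \cite{RZ}. For each factor $\GL_n$, the scheme $\mathcal M$ classifies subbundles $\mathcal F_0,\dots,\mathcal F_n=\mathcal F_0$ of fixed rank in the trivial bundle with basis $e_1,\dots,e_n$, such that $\phi_i\mathcal F_{i-1}\subset\mathcal F_i$. Here $\phi_i$ multiplies $e_i$ by $q$ and fixes the other basis vectors. The quotient by $\mathcal F_i$ corresponds to $\mathrm{Lie}\,\mathcal G_i$. The diagonal torus acts on $\mathcal M$, and each Iwahori orbit in the special fibre contains a fixed point \cite{Gor}. So we can lift $x$ to a point $\tilde x$ whose image $y\in\mathcal M$ is given by
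\[
\mathcal F_i=\langle e_s:s\in S_i\rangle,\qquad S_{i-1}\setminus\{i\}\subset S_i,\qquad S_n=S_0 .
\]
If the $S_i$ were all equal, each $\phi_i$ would be an isomorphism either on the subspace or on the quotient. Then each $H_i$ would be multiplicative or \'etale. As $x$ is not ordinary, there is a factor and an index $s$ which lies in some of the $S_i$ but not in all. Going around the cycle, $s$ can leave only at step $s$. Hence it leaves exactly once and enters exactly once, at a step $s'\neq s$.

Consider the torus-stable neighbourhood of $y$ on which the $e_t$ with $t\notin S_i$ form a basis modulo $\mathcal F_i$. Let $c_i$ be the determinant of $\phi_i$ on the quotient bundles in these bases. It is an eigenfunction for the torus. Up to a sign independent of $i$, its weight is
\[
\beta_i=\sum_{t\in S_i}\epsilon_t-\sum_{t\in S_{i-1}}\epsilon_t ,
\]
where the $\epsilon_t$ are the coordinate characters. Over the strict henselization at $\tilde x$, the scheme $H_i$ has an equation $z^q=c_i'z$, with $\F_q^\times$ acting on $z$ by the Teichm\"uller character \cite{OT}. Both $c_i$ and $c_i'$ generate the Fitting ideal of the cotangent module of $H_i$. They therefore differ by a unit, and units are $(q-1)$-th powers. By smooth base change we may compute the stalk at $y$, using the cover $z_i^{q-1}=c_i$ of the generic fibre.

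Let $\nu$ be the $s$-th coordinate cocharacter. Let $t\in\mathbb G_m$ act on the neighbourhood of $y$ by $\nu(t)^{q-1}$. This action lifts to the cover by $z_i\mapsto t^{\langle\beta_i,\nu\rangle}z_i$. A connected group acts trivially on the stalks of an equivariant sheaf at a fixed point. On the other hand, the Teichm\"uller lift of $\zeta$ acts trivially on the base, and it acts on the cover as $(\delta_{s'}\delta_s^{-1})^{\pm1}$. Therefore $\delta_s-\delta_{s'}$ kills the stalks, and so does $D_q$.
\end{proof}

\subsection{A Hartogs principle}

\begin{definition}
A compact $\Lambda$-module $Z$ is \emph{negligible} if there is an integer $a$ such that $D_q^a$ kills the coinvariants $Z_{I_q^+}$ for all $q\in Q\setminus S$.
\end{definition}

Taking coinvariants under the pro-$q$ group $I_q^+$ is exact. So subquotients of a negligible module are negligible, and so are products of copies of it. By Proposition \ref{vander}, $H^j(C)$ is negligible for $j\neq d$.

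\begin{lemma}\label{orth}
If $Z$ is negligible, then $R\Hom_\Lambda(Z,\Lambda)=0$. Hence $R\Hom_\Lambda(Z,C)=0$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $\cO$ and $\F$ the residue field. The ring $\Lambda$ is $\varpi$-adically complete and torsion free, and $Z/\varpi$ and $Z[\varpi]$ are negligible. We may therefore replace $\cO$ by $\F$. Let $A$ be the discrete dual of $Z$. For open normal $K'\subset K_Q$ we have
\[
\Ext^i_{\F[[K_Q]]}(Z,\F[K_Q/K'])=H^i(K',A),
\]
and the transition maps are corestrictions. It suffices to find, for each $K'$, an open subgroup from which all corestriction maps to $K'$ vanish.

The algebra $\F[\Delta_q]$ is a truncated polynomial algebra in the variables $\delta_i-1$, and $D_q^a$ is a fixed nonzero polynomial in them. The truncation degree tends to infinity with $q$. So we can choose $q$ such that $K'=K'^q\times K_q$ and $D_q^a\ne0$ in $\F[\Delta_q]$. The norm element spans the socle of this local algebra, hence is a multiple of $D_q^a$. It therefore kills $A'=A^{I_q^+}$.

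Let $I_q'\subset I_q$ be the preimage of $\Delta_q$. The corestriction from $K'^q\times I_q^+$ to $K'^q\times I'_q$ is the composite
\[
H^i(K'^q,A')\xrightarrow{\ \text{norm}\ }H^i(K'^q,A'^{\Delta_q})\longrightarrow H^i(K'^q\times\Delta_q,A').
\]
It is zero, and the corestriction from $K'^q\times I_q^+$ to $K'$ factors through it.
\end{proof}

\begin{theorem}\label{hartogs}
\begin{enumerate}
\item $H^j(C)=0$ for $j<d$, and $\bH$ has no nonzero negligible closed submodule.
\item $\End(C)=\End_\Lambda(\bH)$.
\item Let $\Gamma$ be a profinite group. Taking $H^d$ is an equivalence between the lifts of $C$ to $\mathcal D(\Lambda[[\Gamma]])$ and the continuous $\Lambda$-linear actions of $\Gamma$ on $\bH$. Morphisms between lifts correspond to equivariant endomorphisms of $\bH$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $j$ be the lowest degree in which $C$ has cohomology, and let $Z\subset H^j(C)$ be negligible. The map $Z[-j]\to C$ vanishes by Lemma \ref{orth}, so $Z=0$. This proves (1).

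Let $C_1$ and $C_2$ be products of copies of $C$. The cone of $H^d(C_1)[-d]\to C_1$ has negligible cohomology. By Lemma \ref{orth},
\[
R\Hom(C_1,C_2)=R\Hom(H^d(C_1)[-d],C_2).
\]
By (1), the right side has no cohomology in negative degrees, and its $H^0$ is $\Hom(H^d(C_1),H^d(C_2))$. So $H^d$ is fully faithful, as a functor of $\infty$-categories, on the full subcategory $\mathcal P$ of products of copies of $C$. This gives (2).

On complexes in degrees $\le2d$, the forgetful functor $\mathcal D(\Lambda[[\Gamma]])\to\mathcal D(\Lambda)$ is conservative, preserves geometric realizations, and has the left adjoint $\cO[[\Gamma]]\widehat\otimes_\cO-$. By \cite[4.7.3.5]{Lur}, a lift of $C$ is the same as a module structure on $C$ over the resulting monad. Now $\cO[[\Gamma]]$ is a product of copies of $\cO$. So the monad preserves $\mathcal P$ and commutes with $H^d$, and (3) follows from full faithfulness.
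\end{proof}

\section{Density of the generic eigensystems}\label{sec4}

Call an eigensystem $\pi$ of regular weight \emph{generic} if the homomorphism
\[
\Gamma_{\widetilde F}\longrightarrow\prod_{\tau\in\Phi}\PGL_n,\qquad g\longmapsto\big(\rho_\pi(\sigma_\tau^{-1}g\sigma_\tau)\big)_\tau,
\]
has Zariski dense image. An element $x\in\bH$ gives a linear map $V_\lambda\to H^d(X_{K'},V_\lambda)$, $v\mapsto x\otimes v$. Its projections to the eigenspaces are called the \emph{components} of $x$. The goal of this section is the following.

\begin{theorem}\label{dense}
If all generic components of $x\in\bH$ vanish, for all levels and all regular weights, then $x=0$. Moreover, every nonzero $T\in\cH$ is injective on $\bH$.
\end{theorem}

We may enlarge $\cO$ during the proof, and we do so without comment.

\subsection{The $\ell$-adic towers}
Fix the part $K'^\ell$ of a level away from $\ell$. Let $L\subset K_\ell$ be a sufficiently deep principal congruence subgroup, with congruence filtration $L_m$. Then $\Omega=\cO[[L]]$ is a noetherian domain. Let $P=R\Gamma(X_{K'^\ell L},\Omega)$, a finite free complex in degrees $[0,2d]$, and put $\widetilde H=H^d(P)$. The module $\bH$ is the inverse limit of the $\widetilde H$ over all $K'^\ell$.

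By a \emph{functional} we mean a morphism $P\to\Omega[-d]$. Tensoring with the skew field of fractions of $\Omega$ shows that $x\in\widetilde H$ is torsion if and only if every functional kills it.

\begin{lemma}\label{tors}
A closed submodule $Z\subset\bH$ whose image in every $\widetilde H$ is torsion is zero.
\end{lemma}

\begin{proof}
Suppose that $K'_q=I_q^+$, and put $P^*=\Hom_\Omega(P,\Omega)$. By Poincar\'e duality and Proposition \ref{vander}, $D_q^d$ kills $H^j(P^*)$ for $j\neq-d$. Consider the spectral sequence
\[
\Ext^i_\Omega(H^{-j}(P^*),\Omega)\Longrightarrow H^{i+j}(P).
\]
The torsion of $\widetilde H$ is the kernel of the edge map to $\Hom(H^{-d}(P^*),\Omega)$. It is filtered by subquotients of $\Ext^i(H^{i-d}(P^*),\Omega)$ for $1\le i\le d$, so $D_q^{d^2}$ kills it. Passing to the limit, $D_q^{d^2}$ kills $Z_{I_q^+}$. Thus $Z$ is negligible, and it vanishes by Theorem \ref{hartogs}(1).
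\end{proof}

\begin{lemma}\label{planch}
Let $0\ne T\in\cH$ and $x\in\widetilde H$. If $Tx$ is torsion, then so is $x$.
\end{lemma}

\begin{proof}
This is the usual limit multiplicity argument. Fix a regular $\lambda$ and put $H_m=H^d(X_{K'^\ell L_m},V_\lambda)$. Its dimension is proportional to $[L:L_m]$.

Take a nontrivial double coset in $\cH$. A fixed point of its correspondence gives an element $1\ne\gamma\in G(\Q)$ lying in a compact subgroup of $G(\mathbb R)$. The reduced characteristic polynomial of $\gamma$ has bounded denominators and bounded archimedean size, so it belongs to a finite set. As $m$ grows it is $\ell$-adically arbitrarily close to $(X-1)^n$. Since $\gamma$ is semisimple, there is no fixed point for large $m$. The Lefschetz formula then gives $\tr(h\mid H_m)=h(1)\dim H_m$, for each $h\in\cH$ and all large $m$.

Identify $\Ql$ with $\mathbb C$. By the last formula, the Satake parameters on $H_m$ at the finitely many primes involved in $T$ become equidistributed for the Plancherel measure. The zero set of $T$ is closed and has measure zero. Hence the kernel and the cokernel of $T$ on $H_m$ have dimension $o([L:L_m])$.

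For a finite free complex over $\Omega$, the Betti numbers at level $L_m$, divided by $[L:L_m]$, converge to the ranks of its cohomology groups (Harris; see \cite[Theorem 2.1]{BLLS}). Apply this to the cone of $T$ on $P$, tensored with a lattice in $V_\lambda$. We find that the cone of $T$ has torsion cohomology, which proves the lemma.
\end{proof}

\subsection{Irreducible representations with small image}

\begin{lemma}\label{small}
There is a nonzero $T\in\cH$, depending only on $K'^\ell$, with the following property. If $\pi$ has regular weight and level $K'^\ell$ away from $\ell$, if $\rho_\pi$ is irreducible, and if $\pi$ is not generic, then $\pi(T)=0$.
\end{lemma}

\begin{proof}
We give finitely many nonzero elements of $\cH$, one of which vanishes at each such $\pi$. Then $T$ is their product.

Suppose that $\rho_\pi$ is induced from a proper extension $F'/F$. The degree and the set of ramified primes of $F'$ are bounded, so there are finitely many possible $F'$. For each, choose $\fp$ of degree one outside $Q$ whose Frobenius has no fixed point on $\Hom_F(F',\overline\Q)$. Then $\pi(T_{\fp,1})=0$.

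Suppose that $\rho_\pi$ is not induced. Its restriction to each open normal subgroup is isotypic. As the Hodge--Tate weights are distinct, this restriction is irreducible. So the Zariski closure $H$ of the image in $\PGL_n$ has a semisimple and irreducible identity component $H^0$. There are finitely many such groups $H^0$ up to conjugacy, and each has finite index in its normalizer. If $H^0\neq\PGL_n$, then its rank is less than $n-1$. In that case some nonzero conjugation-invariant regular function on $\PGL_n$ vanishes on the normalizer. We view it as a Hecke operator at a fixed prime of degree one outside $Q$.

Finally suppose that $H=\PGL_n$. By Goursat's lemma, two of the projections of $\Gamma_{\widetilde F}$, say at $\tau\neq\tau'$, differ by an automorphism of $\PGL_n$. Fix a place of $\overline\Q$ over a prime $p\notin Q$ which splits completely in $F$. Through $\tau$ and $\tau'$ it induces primes $\fp$ and $\fp'$ of $F$ over different places of $F^+$. Then $\tr\mathrm{ad}\rho_\pi(\Fr_\fp)=\tr\mathrm{ad}\rho_\pi(\Fr_{\fp'})$, which is a nontrivial Hecke relation.
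\end{proof}

\subsection{Reducible representations}
Irreducibility of $\rho_\pi$ is not available to us in general, even when the base change is cuspidal. We exclude reducible representations by varying the weight at a fixed level. The argument is close in spirit to the faithfulness of Verma modules over Iwasawa algebras \cite{AW}.

\begin{proposition}\label{red}
Let $x\in\widetilde H$. Suppose that, for every regular $\lambda$, the nonzero components of $x$ in $H^d(X_{K'^\ell L},V_\lambda)$ all have reducible $\rho_\pi$. Then $x$ is torsion.
\end{proposition}

\begin{proof}
Let $\pi$ have level $K'^\ell L$ and regular weight $\lambda$, and let $\rho'\subset\rho_\pi$ have dimension $e$ with $0<e<n$. By Theorem \ref{galois},
\[
\eta=(\det\rho')^n(\det\rho_\pi)^{-e}
\]
comes from an algebraic Hecke character whose conductor divides a fixed ideal $\mathfrak f$. Fix a prime $\fp=(y)$ of degree one outside $Q$ with $y\equiv1\bmod\ell^2\mathfrak f$. The value $\eta(\Fr_\fp)$ is a monomial in the conjugates of $y$, with exponents given by the Hodge--Tate weights of $\eta$. Each of these weights is a constant plus
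\[
\pm\Big(n\sum_{i\in I}\lambda_{\sigma,i}-e\sum_{i=1}^n\lambda_{\sigma,i}\Big)
\]
for a subset $I$ of size $e$. Let $A$ be the diagonal torus of $G_{\Ql}$. Let $A_1$ be the group of its elements which are congruent to $1$ modulo $\ell^2$ and have determinant one in each factor. This group meets the centre trivially. We have shown that $\eta(\Fr_\fp)=c\,\lambda(t)$, where $(c,t)$ lies in a finite subset of $\Ql^\times\times A_1$ independent of $\pi$ and $\lambda$.

Let $\alpha_1,\dots,\alpha_n$ be the variables whose elementary symmetric functions are the $T_{\fp,i}$. Let $J$ run through the proper nonempty subsets of $\{1,\dots,n\}$, and expand
\[
\prod_{(c,t)}\prod_J\Big(\prod_{i\in J}\alpha_i^n\prod_{i=1}^n\alpha_i^{-|J|}-c\,[t]\Big)=\sum_{t\in\mathcal T}T_t\,[t]
\]
in the group ring of $A_1$. Here $\mathcal T\subset A_1$ is finite and nonempty, and the $T_t$ are nonzero Hecke operators at $\fp$. By construction, $\sum\lambda(t)T_t$ kills every eigenspace of weight $\lambda$ with reducible $\rho_\pi$.

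Let $\theta$ be a functional and put $m_t=\theta(T_tx)\in\Omega$. The functional induces a map $H^d(X_{K'^\ell L},V_\lambda)\to V_\lambda$ which sends $x'\otimes v$ to $\theta(x')v$. The hypothesis therefore gives
\begin{equation}\label{meas}
\sum_{t\in\mathcal T}\lambda(t)\,m_t=0\quad\text{in }\End(V_\lambda),\text{ for all regular }\lambda .
\end{equation}
We claim that every $m_t$ is zero. Granting this, $T_tx$ is torsion, and Lemma \ref{planch} finishes the proof.

View $(m_t)$ as a measure on the compact set $\mathcal T\times L$. For $g$ in the big cell, let $\mathrm a(g)\in A$ be the diagonal part of its Gauss decomposition. Then $g\mapsto\lambda(\mathrm a(g))$ is a matrix coefficient of $V_\lambda$. Choose $u,v\in G(\mathbb C_\ell)$ congruent to $1$ modulo $\ell$, with entries algebraically independent over $\Ql$. As $L$ is deep, $uLv$ lies in the big cell. Define
\[
\iota:\mathcal T\times L\longrightarrow A(\mathbb C_\ell),\qquad(t,g)\longmapsto t\cdot\mathrm a(ugv).
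\]

This map is injective. Indeed, an equality $\iota(t,g)=\iota(t',g')$ holds identically in $u$ and $v$, by algebraic independence. Applying the fundamental weights $\omega_i$ gives $\omega_i(t)\wedge^ig=\omega_i(t')\wedge^ig'$ in each factor. The case $i=1$ shows that $g'=zg$ with $z$ central. The other cases then show that $t=zt'$. Since $A_1$ meets the centre trivially, $z=1$.

The functions $\lambda\circ\iota$, for $\lambda$ dominant, thus span a unital algebra that separates points. It is dense in the continuous $\mathbb C_\ell$-valued functions, by Kaplansky's theorem \cite{Kap}. Multiplying by the nowhere vanishing function attached to one regular weight, we see that the regular weights already span a dense subspace. By \eqref{meas} the measure kills this subspace, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
The elements of $\bH$ with no generic components form a closed submodule. Let $x\in\widetilde H$ be the image of one of them, and let $T$ be as in Lemma \ref{small}. Proposition \ref{red} applies to $Tx$, so $Tx$ is torsion. By Lemma \ref{planch}, $x$ is torsion. The submodule therefore vanishes by Lemma \ref{tors}. The second assertion follows from Lemmas \ref{planch} and \ref{tors} in the same way.
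\end{proof}

\section{The global congruence relation}\label{sec5}

We first determine the generic eigenspaces, and then pass to the complex $C$.

\subsection{The generic eigenspaces}
The next lemma is a case of the criteria of \cite{Nek,FN}. We include a short proof.

\begin{lemma}\label{gen}
Let $\pi$ be generic and let $H_\pi=H^d(X_{K'},V_\lambda)[\pi]$. Then $H_\pi\cong r(\rho_\pi)\otimes N_\pi$ as a $\Gamma_E$-module, with trivial action on $N_\pi$.
\end{lemma}

\begin{proof}
Write $r=r(\rho_\pi)$. Let $\mathcal G$ be the Zariski closure of $\Gamma_E$ in $\GL(H_\pi)\times\GL(r)$, and let $\overline{\mathcal G}$ be its image in $\GL(r)$. The congruence relation and Chebotarev's theorem give:
\begin{equation}\label{ES}
\text{the characteristic polynomial of $r(g)$ kills $g|_{H_\pi}$, for all $g\in\mathcal G$.}
\end{equation}
So the kernel $U$ of $\mathcal G\to\overline{\mathcal G}$ is unipotent. By genericity, $\overline{\mathcal G}{}^0$ is the product of the image of $\prod_\Phi\mathrm{SL}_n$ and a group of scalars. Hence $U$ is the unipotent radical, and we may lift $\overline{\mathcal G}{}^0$ to a Levi subgroup of $\mathcal G^0$.

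By \eqref{ES}, the weights of $H_\pi$ under this subgroup are weights of $r$. Since $r$ is minuscule, $H_\pi$ is a multiple of $r$ under the Levi subgroup. Thus $\mathrm{Lie}\,U\subset\End(H_\pi)$ is a representation of the adjoint group. If it is nonzero, it contains a vector $Y\ne0$ fixed by a maximal torus. For a general element $t$ of this torus, $t\exp Y$ is not semisimple on $H_\pi$, whereas $r(t)$ has distinct eigenvalues. This contradicts \eqref{ES}, so $U=1$.

It follows that $H_\pi=r\otimes N_\pi$, where $N_\pi$ is a representation of the finite group $\pi_0(\mathcal G)$. Let $y\in\mathrm{SL}_n$ be diagonal, with entries of distinct absolute values. Each component of $\mathcal G$ contains an element $g$ that acts on $r$ as a scalar times $\bigotimes\wedge^{k_\tau}y$ times a permutation of the factors. Then $r(g)$ has exactly one eigenvalue of largest absolute value. By \eqref{ES}, the set of eigenvalues of $r(g)$ is stable under multiplication by the eigenvalues of $g$ on $N_\pi$. The latter are roots of unity, so they equal $1$.
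\end{proof}

\subsection{Integrality}
Let $\mathcal E\subset\End(C)$ be the centralizer of $\cH$. It is a profinite ring containing the images of $\Gamma_E$ and of the $J_w$ for $p\notin Q$. Let
\[
\mathcal R=\prod_{K',\lambda,\pi}\End(H_\pi),
\]
where $\lambda$ is regular and $\pi$ is generic, with the product topology. By Theorems \ref{hartogs}(2) and \ref{dense}, the continuous map $\mathcal E\to\mathcal R$ is injective. Since $\mathcal E$ is compact, we may identify it, with its topology, with a closed subring of $\mathcal R$.

For generic $\pi$ the representation $r(\rho_\pi)$ is irreducible under $\Gamma_{\widetilde F}$. By Lemma \ref{gen}, the algebra $\End(r(\rho_\pi))$ therefore acts canonically on $H_\pi$. We obtain continuous maps
\[
a_i,\ b_{\tau,i}:\Gamma_F\longrightarrow\mathcal R
\]
and a continuous homomorphism $\Gpl\to\mathcal R^\times$ extending the action of $\Gamma_E$.

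\begin{proposition}\label{int}
The maps $a_i$ and $b_{\tau,i}$ take values in $\mathcal E$. If $w$ is a Frobenius element at $p\notin Q$ fixing $\tau$, then $b_{\tau,i}(\sigma_\tau^{-1}w\sigma_\tau)=U_{\tau,w,i}$.
\end{proposition}

\begin{proof}
The Frobenius elements at primes of degree one outside $Q$ are dense in $\Gamma_F$, and $\mathcal E$ is closed. Since $a_i(\Fr_\fp)=T_{\fp,i}$, the assertion about $a_i$ follows. For the same reason it now suffices to prove the last formula. Write it as $b=U$.

At a general point of $\widehat G\rtimes w$, the eigenvalues of $x_\tau$ are algebraically independent of each other and of the remaining components. So an eigenvalue of $\varphi$ determines the eigenline of $\wedge^{k_\tau}x_\tau$ to which it belongs. Hence $U$ is a polynomial in $\varphi$ over the fraction field of $\cH_p$. This gives an identity
\[
TU=\sum_jT_j\varphi^j\quad\text{in }J_w,\qquad T,T_j\in\cH_p,\quad T\neq0 .
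\]
After multiplying by a discriminant, we may assume that $\pi(T)\neq0$ forces the Frobenius elements at all primes of $F$ over $p$ to have distinct eigenvalues under $\rho_\pi$. For such $\pi$, evaluate the identity at the Satake parameter. By Theorem \ref{galois}(1), we get $\pi(T)b=\sum\pi(T_j)w^{fj}$ on $r(\rho_\pi)$. Comparing with Theorem \ref{local}, we find that $b=U$ on $H_\pi$ whenever $\pi(T)\neq0$. Thus $T(b-U)=0$ in $\mathcal R$.

Now let $\pi_0$ be any generic eigensystem. Choose elements $g_j\in\Gamma_{\widetilde F}$ whose images form a basis of $\End(r(\rho_{\pi_0}))$. For each generic $\pi$ let $\mathsf G$ be the matrix of the traces of the $g_jg_k$ on $r(\rho_\pi)$. Cramer's rule gives the polynomial identity
\[
\det(\mathsf G)\,b=\sum_{j,k}\mathrm{adj}(\mathsf G)_{jk}\,\tr(b\,g_k)\,g_j\qquad\text{on }r(\rho_\pi).
\]
All the traces here are polynomials in finitely many values $a_1(g)$, with coefficients in $\cO[1/\ell]$ independent of $\pi$. Hence a suitable multiple $s=\ell^m\det\mathsf G$ satisfies $s\in\mathcal E$ and $sb\in\mathcal E$, and it acts on $H_{\pi_0}$ by a nonzero scalar. The element $sb-sU\in\mathcal E$ is killed by $T$. Since $T$ is injective on $\bH$, this element is zero. So $b=U$ on $H_{\pi_0}$.
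\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}
An element $g$ of the $\tau$-th factor of $\Gamma_F^\Phi$ acts in $\mathcal R$ as $b_{\tau,k_\tau}(g)$ times a power of its cyclotomic character. By Proposition \ref{int} we therefore get a continuous homomorphism $\Pi\to\mathcal E^\times$. It extends the Galois action and sends Frobenius elements outside $Q$ to partial Frobenii.

A polynomial $P$ as in Theorem \ref{B} vanishes in $\mathcal R$, hence in $\mathcal E$. By \eqref{descend} it vanishes on $H^j(X_K,M)$.

By Theorem \ref{hartogs}(3), the action of $\Pi$ on $\bH$ comes from a unique lift of $C$ to $\mathcal D(\Lambda[[\Pi]])$. The same theorem, applied to $\Gamma_E$, identifies the restriction of this lift with the \'etale cohomology complex. Applying $-\otimes_\Lambda^LM$ gives a lift of $R\Gamma(X_K,M)$, functorial in $M$.

The action of $\Pi$ on $\bH$ commutes with $\cH$ and with the translations by $G(\Q_p)$ for $p\in Q$, because a set of topological generators does. A translation is an isomorphism of $C$ with itself, semilinear with respect to an isomorphism between two levels. So all these operators lift uniquely, by Theorem \ref{hartogs}(3) applied to those levels. Restriction and trace maps come from maps of coefficient modules. This proves compatibility with Hecke correspondences.

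Finally we check that nothing depends on $Q$. Any two choices lie in a third, so let $Q\subset Q'$, with corresponding $\Lambda'$ and $C'$. Then $C=C'\otimes^L_{\Lambda'}\Lambda$. The continuous map $\End(C')\to\End(C)$ respects the Galois action and the $J_w$ outside $Q'$. By density it respects the $a_i$, the $b_{\tau,i}$ and the action of $\Pi$. By uniqueness, the lift of $C'$ induces the lift of $C$. A given prime outside $S$ can be omitted from $Q$, so the assertions about Frobenius elements hold outside $S$. \qed

\section{Semisimplicity and the form of the Galois action}\label{sec6}

This section proves Theorem \ref{C}, beginning with its integral part.

\subsection{Integral coefficients}
Let $\T\subset\mathcal E$ be the closed subalgebra generated by the $a_i(g)$. It is a product of profinite local rings, and it surjects onto $\T(K,M)$. It embeds in the product of the coefficient fields of the generic $\pi$. So the $a_i$ define a continuous $\T$-valued determinant \cite[Example 2.32]{Che}, and this determinant defines $\bar\rho_\fm$.

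\begin{proof}[Proof of Theorem \ref{C}(3)]
By \cite[Theorem 2.22]{Che}, the determinant comes from a representation $\rho_\fm:\Gamma_F\to\GL_n(\T_\fm)$. By Nakayama's lemma, $\T_\fm[\Gamma_F]\to M_n(\T_\fm)$ is surjective. The matrix algebra $\End_{\T_\fm}(r(\rho_\fm))$ acts on all the generic $H_\pi$ that belong to $\fm$, so it maps to $\mathcal R$.

The operator $b_{\tau,1}(x)$ is linear in $x$. For an elementary matrix $E_{st}$, the operator $b_{\tau,1}(E_{st})$ is therefore a $\T_\fm$-linear combination of operators $b_{\tau,1}(g)$, and so it lies in $\mathcal E$. These operators generate the matrix algebra. Indeed, products of the $b_{\tau,1}(E_{ss})$ give the projectors onto the weight lines, and the $b_{\tau,1}(E_{st})$ connect these lines with coefficients $\pm1$.

Thus $\End_{\T_\fm}(r(\rho_\fm))$ acts on the summand $C_\fm$, and $\Pi$ acts through it. Morita equivalence gives the tensor decomposition of the cohomology. The whole group $\Gpl$ acts on $\bH_\fm$ through the same algebra. The proof of Theorem \ref{hartogs}(3) applies to the summand $C_\fm$ and gives the last assertion.
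\end{proof}

\subsection{Rational coefficients}
Let $H=H^j(X_K,V)[\pi]$ be a nonzero eigenspace. By continuity the $a_i(g)$ act on it by scalars. By Theorem \ref{B}, $a_1$ is a pseudocharacter of dimension $n$, hence the trace of a semisimple representation $\rho_\pi$. Let $R$ be the Cayley--Hamilton quotient of $\Ql[\Gamma_F]$ for this pseudocharacter.

Extend $b_{\tau,1}$ to a linear map $X_\tau:\Ql[\Gamma_F]\to\End(H)$. Let $N_k$ be the polynomial which expresses the $k$-th elementary symmetric function in terms of power sums, and put
\[
W_\tau(x)=N_{k_\tau}\big(X_\tau(x),X_\tau(x^2),\dots,X_\tau(x^{k_\tau})\big).
\]
On $r(\rho)$ the same formula gives $\wedge^{k_\tau}\rho(x)$. Each of the following properties is a family of polynomial identities valid on every $r(\rho)$. By Theorem \ref{B}, applied with $\cO$ large enough, they hold on $H$.
\begin{enumerate}
\item[(a)] The $X_\tau$ factor through $R$. They are homomorphisms of Lie algebras, with commuting images for different $\tau$.
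\item[(b)] $W_\tau$ is multiplicative, $W_\tau(1)=1$, and the derivative of $W_\tau$ at $1$ is $X_\tau$.
\item[(c)] The $\tau$-th factor of $\Gamma_F^\Phi$ acts by $W_\tau$, with Tate twist $k_\tau(k_\tau-1)/2$.
\item[(d)] $X_\tau(x)$ is killed by the polynomial whose roots are the sums of $k_\tau$ eigenvalues of $\rho_\pi(x)$ with distinct indices.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{C}(2)]
If $\rho_\pi$ is irreducible, then $R=M_n(\Ql)$. By (a) and (b), $H$ is an algebraic representation of $\prod_\Phi\GL_n$. By (d), its weights are among those of the minuscule representation $\bigotimes\wedge^{k_\tau}$, so it is a multiple of that representation. By (c), $H=r(\rho_\pi)\otimes N$, where $N$ is a representation of the finite group $\Pi/\Gamma_F^\Phi\subset\mathfrak S$.

It remains to see that each $\gamma\in\Pi\cap\mathfrak S$ acts trivially on $N$. The $X_\tau(g)$ generate $\End(r(\rho_\pi))$, so we may choose monomials $y_k$ in them which form a basis. As in the proof of Proposition \ref{int}, Cramer's rule gives an identity $s\gamma=\sum s_ky_k$ valid on every $r(\rho)$. Here $s$ and the $s_k$ are polynomials in the $a_1(g)$, and $s$ does not vanish at $\rho_\pi$. By Theorem \ref{B} the identity holds on $H$. So $\gamma$ acts through the factor $r(\rho_\pi)$ alone.
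\end{proof}

\begin{proposition}\label{weights}
Suppose that $\rho_\pi=\bigoplus_i\rho_i$, where the $\rho_i$ are irreducible and pure of pairwise distinct weights $w_i$. Then $H$ is a semisimple $\Gamma_E$-module.
\end{proposition}

\begin{proof}
Put $n_i=\dim\rho_i$. Since $\rho_\pi$ is multiplicity free, $R$ is a generalized matrix algebra \cite[Theorem 1.4.4]{BC}. It has orthogonal idempotents $e_i$ with sum $1$ and with $e_iRe_i=M_{n_i}(\Ql)$. The subspace $I=\bigoplus_{i\neq i'}e_iRe_{i'}$ is a nilpotent ideal, equal to the kernel of $\rho_\pi$. We show that $X_\tau(I)=0$.

Put $\mathfrak g=\sum_\tau X_\tau(R)$ and $\mathfrak n=\sum_\tau X_\tau(I)$. Then $\mathfrak n$ is a nilpotent ideal of the Lie algebra $\mathfrak g$, and $\mathfrak n=[\mathfrak g,\mathfrak n]$. So $\mathfrak n$ kills every irreducible $\mathfrak g$-subquotient $H'$ of $H$. By (b), $H'$ is an irreducible algebraic representation of $\prod_{\tau,i}\GL_{n_i}$. Each $X_\tau(e_i)$ acts on it by a scalar $m_{\tau,i}$, and its determinant is the character
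\[
\prod_{\tau,i}\det\nolimits_{\tau,i}^{\,m_{\tau,i}\dim H'/n_i}.
\]
By (c), $H'$ is also a subquotient for $\Gamma_{\widetilde F}$. The local system $V$ is pure of weight zero \cite[5.6.2]{Pink}, so $H$ is pure of weight $j$. Computing the weight of $\det H'$ by (c) gives
\[
\sum_{\tau,i}m_{\tau,i}w_i=j+\sum_\tau k_\tau(k_\tau-1).
\]
The right side does not depend on $H'$. Hence $h=\sum_{\tau,i}w_iX_\tau(e_i)$ has a single eigenvalue on $H$, and $\mathrm{ad}\,h$ is nilpotent. For $x\in e_iRe_{i'}$ we have $[h,X_\tau(x)]=(w_i-w_{i'})X_\tau(x)$. So $X_\tau(x)=0$ when $i\neq i'$.

The $W_\tau$ therefore define an algebraic representation of $\prod_{\tau,i}\GL_{n_i}$ on $H$. Up to a Tate twist, $\Gamma_{\widetilde F}$ acts through it by the conjugates of the $\rho_i$. These conjugates are semisimple on $\Gamma_{\widetilde F}$, so the Zariski closure of its image is reductive. Thus $H$ is semisimple for $\Gamma_{\widetilde F}$, and hence for $\Gamma_E$.
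\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
For $B$ as in the statement, every cohomological automorphic representation of $G$ has a weak base change to $B^\times$ \cite[A.3.1, A.5.2]{CL}. Its Jacquet--Langlands transfer is a discrete automorphic representation of $\GL_n$. It is built from a cuspidal representation of $\GL_{n/e}$, for some $e\mid n$, which is square integrable at a finite place \cite[VI.1]{HT}. Consequently
\[
\rho_\pi=\rho_0\oplus\rho_0(-1)\oplus\dots\oplus\rho_0(1-e),
\]
where $\rho_0$ is pure and has an indecomposable Weil--Deligne representation at that place \cite{TY,Car}. The second reference covers places above $\ell$. So $\rho_0$ is irreducible, and Proposition \ref{weights} applies to every eigenspace. The cohomology is the direct sum of its eigenspaces, and the theorem follows.
\end{proof}

\end{document}
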